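\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\n}{\mathfrak n}
\newcommand{\M}{\mathbf M}
\newcommand{\D}{\mathcal D}
\newcommand{\LC}{\mathrm{LC}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\spt}{spt}

\title{Lipschitz extensions and filling functions of nilpotent groups}
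\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
We characterize, for every $n$, the Carnot groups into which all Lipschitz maps defined on subsets of $\R^n$ can be extended. They are exactly the groups that, with a left-invariant Riemannian metric, have Euclidean filling functions up to dimension $n$.

The same criterion holds for every simply connected nilpotent Lie group, and such a group satisfies it if and only if its asymptotic cone does. Hence the range of dimensions in which a nilpotent group has Euclidean filling functions depends only on its asymptotic cone, although the filling functions themselves do not.

\paragraph*{Keywords}
Lipschitz extension property, Carnot groups, nilpotent groups, filling functions, asymptotic cones, integral currents

\paragraph*{MSC (2020)} 53C17, 22E25, 20F65, 49Q15, 26A16.

\section{Introduction}

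A pair of metric spaces $(Z,X)$ has the \emph{Lipschitz extension property}, or LEP, when each Lipschitz map from a subset of $Z$ to $X$ is the restriction of a Lipschitz map defined on all of $Z$. If $Z=\R^n$ and $X$ is complete, it suffices to fill Lipschitz spheres of dimension at most $n-1$ by Lipschitz balls, with a linear bound on the constants, see \cite{LS}. The difficulty is to recognize the targets in which this can be done.

Carnot groups are a basic test case, because a Lipschitz map into one of them has to solve a system of contact equations. Extension theorems were obtained by Gromov from regular isotropic planes \cite[Section 3.5]{Gromov}, by Magnani for Allcock groups \cite{Magnani10}, and by Wenger and Young for jet groups \cite{WY10}. Each of them exploits special features of the Lie bracket. Obstructions were found in \cite{BF,RW}. Antonelli and Merlo \cite{AM} showed that extension can fail for intrinsic Lipschitz graphs, even one-dimensional ones. They also pointed out the lack of a general criterion for the LEP of a pair of Carnot groups. In this paper we give such a criterion for Euclidean domains and arbitrary targets.

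The criterion involves only volumes of fillings. Lipschitz fillings are a standard way to bound these volumes, see \cite{Young}, and Basso, Wenger and Young \cite{BWY} proved that Lipschitz connectedness implies Euclidean isoperimetric inequalities in all spaces of finite Nagata dimension. In the opposite direction, Lytchak, Wenger and Young \cite[Theorem 1.4]{LWY} derived from a quadratic isoperimetric inequality the extension of $\alpha$-H\"older maps on $\R^2$ for all $\alpha<1$. See also \cite{VW} for recent work on fillings of Lipschitz spheres. We prove the converse implication for nilpotent groups, in every dimension and with exponent one.

Let $N$ be a simply connected nilpotent Lie group with a left-invariant Riemannian metric. By Pansu's theorem \cite{Pansu83}, its asymptotic cone is a Carnot group $\G$ with a Carnot--Carath\'eodory distance. Every Carnot group arises in this way, from a Riemannian metric on the group itself. We say that $N$ has \emph{Euclidean filling functions up to dimension $n$} if there is a constant $C$ such that
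\begin{itemize}
\item every closed Lipschitz curve of length $L$ in $N$ bounds a Lipschitz disc of area at most $CL^2$;
\item for $2\le k\le n-1$, every integral $k$-cycle $S$ in $N$ bounds an integral current of mass at most $C\,\M(S)^{(k+1)/k}$.
\end{itemize}
Only large curves and cycles matter here. If $N$ has a lattice, these are the usual bounds $\delta(L)\preceq L^2$ and $\mathrm{FV}^{k+1}(v)\preceq v^{(k+1)/k}$ for its Dehn function and its filling volume functions.

The following is the main result. It is proved at the end of Section \ref{sec:nilpotent}.

\begin{theorem}\label{thm:main}
Let $N$ be a simply connected nilpotent Lie group with a left-invariant Riemannian metric, let $\G$ be its asymptotic cone, and let $n\ge2$. The following are equivalent.
\begin{itemize}
\item[(i)] $(\R^n,\G)$ has the LEP.
\item[(ii)] $(\R^n,N)$ has the LEP.
\item[(iii)] $N$ has Euclidean filling functions up to dimension $n$.
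\item[(iv)] Every closed Lipschitz curve in $\G$ is the trace of a $W^{1,2}$ map of the disc, and for $2\le k\le n-1$ every Lipschitz $k$-sphere in $\G$ bounds a compactly supported integral current.
\end{itemize}
When these conditions hold, the extensions in (i) and (ii) increase the Lipschitz constant by a bounded factor.
\end{theorem}

The new implications are (iv)$\Rightarrow$(i) and (i)$\Rightarrow$(ii). The implication (ii)$\Rightarrow$(iii) is contained in \cite{BWY}, and (iii)$\Rightarrow$(iv) follows \cite{Wenger,LWY}. Condition (iv) asks for no estimate at all, and it holds in particular when the Lipschitz homotopy groups of $\G$ vanish up to degree $n-1$.

Since (i) mentions only the cone, we obtain a statement about filling functions alone.

\begin{corollary}\label{cor:cone}
If two simply connected nilpotent Lie groups have biLipschitz equivalent asymptotic cones, then they have Euclidean filling functions up to the same dimension. In particular, a nilpotent group has at most quadratic Dehn function if and only if the associated Carnot group does.
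\end{corollary}

This is special to the Euclidean range: Llosa Isenrich, Pallier and Tessera \cite{LIPT} found nilpotent groups with the same cone and different Dehn functions.

The theorem also bears on non-abelian domains. The Nagata dimension of a Carnot group $\mathbb H$ equals its topological dimension \cite{LDR}. So, by Lemma \ref{lem:LEP}, the pair $(\mathbb H,\G)$ has the LEP as soon as (iii) holds with $n=\dim\mathbb H$. Conversely, the LEP of $(\mathbb H,\G)$ forces (iii) whenever $\mathbb H$ has a horizontal abelian subgroup of dimension $n$. We do not close the gap between these two conditions. As for intrinsic Lipschitz graphs, Theorem \ref{thm:main} settles the extension problem for the product splittings $\R^n\times\G$, where intrinsic Lipschitz maps are ordinary Lipschitz maps.

Let us outline the proof. Subdividing a filling again and again loses a constant factor at each scale, and this leads only to H\"older maps. To avoid the loss we consider Lipschitz maps on a cube with finitely many holes, and we measure the total volume that the holes would need in order to carry $1$-Lipschitz boundary values. If this volume is small, the holes can be moved apart and enlarged. The construction can then be restarted inside each of them with no loss at all, see Proposition \ref{prop:criterion}. Self-similar constructions on perforated cubes go back to Kaufman \cite{Kaufman}, and were used to fill spheres in Heisenberg groups by Wenger and Young \cite{WY14}.

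The small volume comes from rectifiability. Up to a small mass, an integral current in $\G$ is close to finitely many pieces of horizontal planes, and these need no holes. We discretize the remainder as in \cite{BWY}, and the Hurewicz theorem assembles all the pieces into one map, see Proposition \ref{prop:currents}. This step gives no control on Lipschitz constants, which is recovered by compactness and dilations. Finally, horizontal planes of $\G$ need not exist in $N$. They do exist up to a relative error $r^{-1/s}$ at scale $r$, where $s$ is the step, and these errors are summable over dyadic scales, see Lemma \ref{lem:flat}.

\section{Preliminaries}\label{sec:prelim}

We fix $n\ge2$. Cubes are closed and have sides parallel to the axes. They are $n$-dimensional unless stated otherwise, and $\ell(Q)$ is the side length of $Q$. A homothety is a map $x\mapsto ax+b$ with $a>0$. For two maps with the same domain, $d(f,f')$ is their uniform distance. The letter $C$ denotes constants that depend only on $n$ and on the target space.

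\begin{definition}[Lipschitz connectedness]
A metric space $X$ is $\LC_k$ if there is $c\geq1$ such that, for $0\le j\le k$, every $L$-Lipschitz map from the boundary of a $(j+1)$-dimensional cube to $X$ has a $cL$-Lipschitz extension to the cube.
\end{definition}

Geodesic spaces are $\LC_0$, and $c$ does not change when the metric is multiplied by a constant.

\begin{lemma}\label{lem:LEP}
Let $X$ be a complete metric space with a transitive group of isometries. Then $(\R^n,X)$ has the LEP if and only if $X$ is $\LC_{n-1}$. In this case $(Z,X)$ has the LEP, with a linear bound on the constants, for every $Z$ of Nagata dimension at most $n$.
\end{lemma}

\begin{proof}
The sufficiency of $\LC_{n-1}$ and the last assertion are \cite[Theorem 1.5]{LS}. If $X$ is not $\LC_{n-1}$, there are cubes $Q_i$ of dimension at most $n$ and $1$-Lipschitz maps $f_i$ on their boundaries that have no $i$-Lipschitz extension. We may assume that the images have a common point. Place the cubes in $\R^n$ so that $\dist(Q_i,Q_j)\ge\diam Q_i+\diam Q_j$ for $i\neq j$. The union of the $f_i$ is then $1$-Lipschitz and has no Lipschitz extension.
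\end{proof}

The next lemma follows by induction on the dimension of the cells, because the boundary of a cube of dimension at least two is quasiconvex.

\begin{lemma}\label{lem:skeleton}
Let $X$ be $\LC_{n-2}$. Consider a subcomplex of a cubical grid of mesh $\rho$ in $\R^n$, and a map $u$ into $X$ defined on all its vertices and on some of its cells of dimension at most $n-1$. Suppose that $u$ is $L$-Lipschitz on each of these cells, and that the endpoints of every edge have images at distance at most $L\rho$. Then $u$ extends to all cells of dimension at most $n-1$, and the extension is $CL$-Lipschitz on each of them.
\end{lemma}

\begin{definition}[The asymptotic cone]
Let $\n=\n^{(1)}\supset\dots\supset\n^{(s)}\supset\n^{(s+1)}=0$ be the lower central series of the Lie algebra of $N$. Let $V_i$ be the orthogonal complement of $\n^{(i+1)}$ in $\n^{(i)}$, and let $\delta_t$ act on $V_i$ as multiplication by $t^i$. We identify $N$ with $\n$ through the exponential map, and write $*$ and $d$ for its product and distance. For $t\ge1$ put
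\[
x*_ty:=\delta_{1/t}(\delta_tx*\delta_ty),\qquad d_t(x,y):=t^{-1}d(\delta_tx,\delta_ty).
\]
As $t\to\infty$, the products $*_t$ converge locally uniformly to a product $*_\infty$. The Carnot group $\G$ is $(\n,*_\infty)$, with the Carnot--Carath\'eodory distance $d_\infty$ given by the norm of $V_1$.
\end{definition}

Both $N$ and $\G$ are proper, geodesic and doubling. We use three further facts. The first two are due to Guivarc'h and Pansu, see \cite{Pansu83,Breuillard}.
\begin{itemize}
\item[(N1)] If $x=\sum x_i$ with $x_i\in V_i$, then $1+d(0,x)$ is comparable to $1+\max_i|x_i|^{1/i}$. Hence the $d_t$-balls of a given radius around $0$ lie in a compact set independent of $t\ge1$.
\item[(N2)] $d_t\to d_\infty$ uniformly on compact sets.
\item[(N3)] For every $R$ there is $K$ such that each $L$-Lipschitz map $\partial Q\to N$ with $L\ell(Q)\le R$ has a $KL$-Lipschitz extension to $Q$. Indeed, after a left translation the image lies in a fixed Euclidean ball of $\n$, on which $d$ is biLipschitz equivalent to the Euclidean distance.
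\end{itemize}

\begin{definition}[Flat maps]
A linear map $\Lambda:\R^n\to V_1$ is \emph{isotropic} if $[\Lambda x,\Lambda y]\in\n^{(3)}$ for all $x,y$, that is, if its image is an abelian subgroup of $\G$. A \emph{flat map} is a map $x\mapsto g*_\infty\Lambda x$, with $g\in\G$ and $\Lambda$ isotropic. Its Lipschitz constant is $\|\Lambda\|$.
\end{definition}

We fix an isometric embedding $\G\subset\ell^\infty$.

\begin{lemma}\label{lem:Pansu}
Let $E\subset\Sigma\subset\R^n$ with $E$ closed, and let $\Phi:\Sigma\to\ell^\infty$ be $\lambda$-Lipschitz with $\Phi(E)\subset\G$. Then almost every $x\in E$ is a density point of $E$ and admits a $\lambda$-Lipschitz flat map $\mu$ such that $\|\Phi(y)-\mu(y)\|=o(|y-x|)$ as $y\to x$ in $\Sigma$.
\end{lemma}

\begin{proof}
For $y\in E$ this is Pansu's differentiability theorem \cite{Pansu89}, in the version for measurable domains \cite{Magnani01}. For the other points, use that $\dist(y,E)=o(|y-x|)$.
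\end{proof}

Integral currents are those of Ambrosio and Kirchheim \cite{AK}. We need the following results.
\begin{itemize}
\item[(C1)] If $T$ is an integral $n$-current in $\G$ and $\eta>0$, there are finitely many compact sets $E_j\subset\R^n$, Lipschitz maps $\varphi_j:E_j\to\G$ and signs such that $\M(T-\sum_j\pm(\varphi_j)_\#\cur{E_j})\le\eta$. This follows from \cite[Theorem 4.5]{AK}.
\item[(C2)] In a compact metric space, a sequence of integral currents with bounded masses and boundary masses has a subsequence that converges weakly to an integral current \cite[Theorems 5.2 and 8.5]{AK}.
\item[(C3)] Consider a finite simplicial complex made of standard Euclidean simplices. If a simplicial $(n-1)$-cycle bounds an integral current $T$ in the complex, then it bounds a sum of at most $C'\M(T)$ oriented $n$-simplices, where $C'$ depends only on the dimension of the complex. This is the Federer--Fleming deformation theorem, see \cite[Appendix]{BWY}.
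\end{itemize}

We now introduce the objects on which the proofs are built.

\begin{definition}[Perforated fillings]
Let $f:\partial Q\to X$ be Lipschitz. A \emph{perforated filling} of $f$ consists of a finite, possibly empty, family of cubes $P\subset Q$ with disjoint interiors, called \emph{holes}, and of a Lipschitz map $v:Q\setminus\bigcup\inte P\to X$ that extends $f$. We say that $P$ \emph{carries} the map $v|_{\partial P}$. The filling is \emph{reducing} if every hole has side at most $\ell(Q)/2$ and carries a $1$-Lipschitz map.

A \emph{copy} of $f$ is its precomposition with a homothety. We put $\size(f):=\Lip(f)\ell(Q)$, and we define the \emph{defect} of $f$ as
\[
\D(f):=\inf\sum_P\size(v|_{\partial P})^n,
\]
where the infimum is taken over all perforated fillings of $f$.
\end{definition}

The defect is invariant under homotheties and reflections of the domain, and it vanishes if $f$ has a Lipschitz extension to $Q$.

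Two gluing rules will be used without comment. If some holes of a $K$-Lipschitz perforated filling are replaced by $K$-Lipschitz perforated fillings of the maps they carry, the result is $K$-Lipschitz. If $Q$ is partitioned into finitely many cubes and a map is $K$-Lipschitz on the boundary of each, then it is $K$-Lipschitz on the union of the boundaries. Both follow by cutting a segment where it crosses the boundaries of the cubes. In particular, for every perforated filling $v$ of $f$,
\begin{equation}\label{eq:subadd}
\D(f)\le\size(f)^n,\qquad \D(f)\le\sum_P\D(v|_{\partial P}).
\end{equation}

\begin{lemma}\label{lem:iteration}
Let $X$ be complete and $\LC_{n-2}$. Suppose that, for some $K$, every $1$-Lipschitz map from the boundary of any cube to $X$ has a $K$-Lipschitz reducing filling. Then $X$ is $\LC_{n-1}$.
\end{lemma}

\begin{proof}
By rescaling the domain, it suffices to extend a $1$-Lipschitz map $f:\partial Q\to X$. Apply the hypothesis to $f$, then to the maps carried by the holes, and so on. After $k$ rounds we have a $K$-Lipschitz perforated filling whose holes have side at most $2^{-k}\ell(Q)$. These maps extend one another and the union of their domains is dense. By completeness they define a $K$-Lipschitz map on $Q$.
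\end{proof}

\begin{lemma}\label{lem:move}
Let $P_1,\dots,P_m\subset Q$ be cubes with disjoint interiors, and let $r_i>0$ satisfy $\sum r_i^n\le2^{-n}\ell(Q)^n$. Then there are disjoint cubes $P_i'\subset Q$ of sides $r_i$ and a Lipschitz map
\[
h:Q\setminus\textstyle\bigcup\inte P_i'\to Q\setminus\bigcup\inte P_i
\]
that fixes $\partial Q$ and maps each $\partial P_i'$ onto $\partial P_i$ by a homothety.
\end{lemma}

\begin{proof}
Round $r_i$ up to a number of the form $2^{-k}\ell(Q)$ in $(r_i,2r_i]$. Cubes with these sides have total volume at most $|Q|$. Taken in decreasing order, they can be placed in $Q$ as non-overlapping dyadic subcubes. Let $P_i'$ be concentric with the $i$-th of them, and let $\frac12P_i$ be concentric with $P_i$ and half as large.

The families $\{P_i'\}$ and $\{\frac12P_i\}$ both consist of disjoint cubes in the interior of $Q$. So a biLipschitz homeomorphism of $Q$ that fixes $\partial Q$ maps each $P_i'$ onto $\frac12P_i$ by a homothety. To build it, contract the cubes towards their centres, move the centres by a diffeomorphism that is a translation near each of them, and expand; here we use $n\ge2$. Finally, compose with the radial projections $P_i\setminus\inte\frac12P_i\to\partial P_i$.
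\end{proof}

For an integer $m\ge3$, let $Q_m$ be the cube concentric with $Q$ of side $(1-2/m)\ell(Q)$.

\begin{lemma}\label{lem:collar}
Let $X$ be $\LC_{n-2}$, let $f,f':\partial Q\to X$ be $L$-Lipschitz, and put $\ell:=\ell(Q)$.
\begin{itemize}
\item[(a)] If $d(f,f')\le\varepsilon$, then $\D(f)\le\D(f')+C\varepsilon(L\ell)^{n-1}$.
\item[(b)] For every $A\ge1$ there are $B,K\geq1$, depending only on $A$, $n$ and $X$, with the following property. If $m\ge3$ and $d(f,f')\le L\ell/(Bm)$, then $f$ has a $KL$-Lipschitz perforated filling in which $Q_m$ is a hole carrying a copy of $f'$, and every other hole has side at most $\ell/m$ and carries an $(L/A)$-Lipschitz map.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $d(f,f')\le L\ell/m$ with $m\ge3$. The shell $Q\setminus\inte Q_m$ is a single layer of at most $2nm^{n-1}$ cubes of side $\ell/m$, all of whose vertices lie on $\partial Q\cup\partial Q_m$. Put $f$ on $\partial Q$ and a copy of $f'$ on $\partial Q_m$, and apply Lemma \ref{lem:skeleton}. We get a $CL$-Lipschitz perforated filling of $f$ whose holes are $Q_m$ and the cubes of the layer. By \eqref{eq:subadd},
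\[
\D(f)\le\D(f')+C(L\ell)^n/m.
\]
If $0<\varepsilon\le L\ell/3$, the choice $m=\lfloor L\ell/\varepsilon\rfloor$ proves (a). If $\varepsilon>L\ell/3$, then (a) follows from $\D(f)\le(L\ell)^n$.

For (b), let $B$ be an integer and perform the same construction with $Bm$ in place of $m$. Extend the map to $Q_{Bm}\setminus\inte Q_m$ by radial projection. The result is a $C_0L$-Lipschitz perforated filling, with $C_0$ independent of $B$ and $m$. Its holes are $Q_m$ and a layer of cubes of side $\rho:=\ell/(Bm)$ along $\partial Q$.

Divide $Q\setminus\inte Q_m$ into blocks of side $B\rho$. Each block contains at most $2nB^{n-1}$ small holes. If $B\ge2n(2C_0A)^n$, then
\[
2nB^{n-1}(C_0A\rho)^n\le2^{-n}(B\rho)^n.
\]
So in each block we may compose with a map from Lemma \ref{lem:move} that replaces these holes by holes of side $C_0A\rho$. The new holes carry $(L/A)$-Lipschitz maps. Up to homothety, only finitely many arrangements of holes in a block occur, and they do not depend on $m$. This bounds the Lipschitz constant.
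\end{proof}

\section{Construction of Lipschitz fillings in a Carnot group}\label{sec:Carnot}

We first reduce Lipschitz connectedness to a statement about one sphere at a time, with no estimates.

\begin{proposition}\label{prop:criterion}
Suppose that $\G$ is $\LC_{n-2}$ and that $\D(f)=0$ for every Lipschitz map $f:\partial Q\to\G$. Then $\G$ is $\LC_{n-1}$.
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:iteration}. By dilations and left translations, it suffices to consider $Q=[0,1]^n$ and the family $\mathcal F$ of $1$-Lipschitz maps $\partial Q\to\G$ that send $0$ to $0$. This family is compact. Let $B$ be given by Lemma \ref{lem:collar}(b) for $A=1$, and choose $f_1,\dots,f_J\in\mathcal F$ such that every element of $\mathcal F$ is within $1/(3B)$ of one of them.

Each $f_j$ has a perforated filling with $\sum_P\size(v|_{\partial P})^n<6^{-n}$. Apply Lemma \ref{lem:move} with new sides slightly larger than $3\size(v|_{\partial P})$. This gives a perforated filling $v_j$ of $f_j$ whose holes carry $\frac13$-Lipschitz maps.

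Given $f\in\mathcal F$, choose $f_j$ within $1/(3B)$ of it and apply Lemma \ref{lem:collar}(b) with $m=3$. Insert a copy of $v_j$ in the hole $Q_3$, which has side $1/3$. We obtain a reducing filling of $f$, whose Lipschitz constant is bounded in terms of $\max_j\Lip(v_j)$.
\end{proof}

We now show that the weak fillings in Theorem \ref{thm:main}(iv) force the defect to vanish. For curves, this is a consequence of Lipschitz truncation.

\begin{proposition}\label{prop:Sobolev}
Let $n=2$. If a Lipschitz map $f:\partial Q\to\G$ is the trace of some $u\in W^{1,2}(Q,\G)$, then $\D(f)=0$.
\end{proposition}

\begin{proof}
Let $Q=[-1,1]^2$, and put $u(x):=f(x/|x|_\infty)$ outside $Q$. Then $u$ is locally $W^{1,2}$ on $\R^2$. Let $g\in L^2(\R^2)$ be supported in $Q$ and dominate there the gradients of the functions $d_\infty(z,u(\cdot))$, for $z\in\G$. Let $Mg$ be its maximal function.

Fix a large $\lambda$. Apply the pointwise inequality for Sobolev functions to $d_\infty(z,u(\cdot))$, with $z$ in a countable dense set. It shows that $u$ is $C\lambda$-Lipschitz on $\{Mg\le\lambda\}$, after removing a null subset of $Q$. Passing to the closure, we get a $C\lambda$-Lipschitz map, still called $u$, on a closed set $F$ with $|\R^2\setminus F|\le|\{Mg>\lambda\}|$. Since $\lambda$ is large, $F$ contains $\R^2\setminus\inte2Q$, and $u|_{\partial(2Q)}$ is a copy of $f$.

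Take a dyadic Whitney decomposition of $\R^2\setminus F$, and let $\Sigma$ be the union of $F$ and of the boundaries of the Whitney squares. At each vertex give $u$ its value at a nearest point of $F$, and join consecutive vertices by geodesics. The distance between consecutive vertices is comparable to their distance from $F$, so $u$ is $C\lambda$-Lipschitz on $\Sigma$.

Partition $2Q$ into the Whitney squares of side larger than $2^{-k}$ and the remaining dyadic squares of side $2^{-k}$. The partition is finite, and all boundaries lie in $\Sigma$. On each square $P$ of the partition put $h_k:=\D(u|_{\partial P})/|P|$. By \eqref{eq:subadd}, we have $h_k\le C\lambda^2$ and $\D(f)\le\int_{2Q}h_k$. Flat maps have no defect, so Lemmas \ref{lem:Pansu} and \ref{lem:collar}(a) give $h_k\to0$ almost everywhere on $F\cap2Q$. Therefore
\[
\D(f)\le C\lambda^2|\{Mg>\lambda\}|.
\]
The right-hand side tends to zero as $\lambda\to\infty$, because $Mg\in L^2$.
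\end{proof}

In higher dimensions we start from a current, which has no parametrization. The next lemma turns a homology of small mass into a perforated filling. We write $\G_\varepsilon$ for the closed $\varepsilon$-neighbourhood of $\G$ in $\ell^\infty$.

\begin{lemma}\label{lem:Hurewicz}
Let $n\ge3$ and suppose that $\G$ is $\LC_{n-2}$. For $0\le i\le m$, let $g_i:\partial Q^i\to\G$ be an $L_i$-Lipschitz map on the boundary of a cube, and put $\sigma_i:=L_i\ell(Q^i)$. Let $0<\varepsilon\le\min_i\sigma_i$, and let $S$ be an integral $n$-current with compact support in $\G_\varepsilon$ such that
\[
\partial S=(g_0)_\#\cur{\partial Q^0}-\sum_{i=1}^m\pm(g_i)_\#\cur{\partial Q^i}.
\]
Then
\[
\D(g_0)\le\sum_{i=1}^m\D(g_i)+C\,\M(S)+C\varepsilon\sum_{i=0}^m\sigma_i^{n-1}.
\]
\end{lemma}

\begin{proof}
Reflecting some domains, we may take all the signs $\pm$ to be $+$. Dividing the metric by $\varepsilon$, which changes neither the doubling constant nor the $\LC_{n-2}$ constant, we may take $\varepsilon=1$.

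\emph{Step 1: a simplicial model.} Let $Z$ be a maximal $1$-separated subset of $\G$. Let $\mathcal R\subset\ell^2(Z)$ be the simplicial complex with vertices $e_z$, whose simplices are spanned by the subsets of $Z$ of diameter at most $6$. By the doubling property, $\mathcal R$ is locally finite and has dimension at most $C$. The formula
\[
p(x):=\frac{\sum_z(3-\|x-z\|)_+\,e_z}{\sum_z(3-\|x-z\|)_+}
\]
defines a $C$-Lipschitz map $p:\G_1\to\mathcal R$, since the denominator is at least $1$ and the number of nonzero terms is bounded. As $\G$ is $\LC_{n-2}$, the assignment $e_z\mapsto z$ extends to a map $q:\mathcal R^{(n-1)}\to\G$ that is $C$-Lipschitz on every simplex.

Triangulate $\partial Q^i$ by simplices of uniformly bounded shape and of diameter between $1/(CL_i)$ and $1/L_i$. This is possible because $\sigma_i\ge1$. Send each vertex $y$ to some $e_z$ with $d_\infty(z,g_i(y))\le1$. This defines a simplicial map $a_i:\partial Q^i\to\mathcal R^{(n-1)}$. For each $x$, the points $z$ that appear in $a_i(x)$ or in $p(g_i(x))$ are within $3$ of $g_i(x)$. Hence the straight homotopy from $p\circ g_i$ to $a_i$ stays in $\mathcal R$, and its mass is at most $C\sigma_i^{n-1}$. Moreover, $q\circ a_i$ is $CL_i$-Lipschitz and $d_\infty(q\circ a_i,g_i)\le C$. By Lemma \ref{lem:collar}(a),
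\begin{equation}\label{eq:close}
|\D(q\circ a_i)-\D(g_i)|\le C\sigma_i^{n-1}.
\end{equation}

\emph{Step 2: a simplicial filling.} Adding the homotopies to $p_\#S$, we obtain an integral current in a finite subcomplex of $\mathcal R$ whose boundary is the simplicial cycle $(a_0)_\#\cur{\partial Q^0}-\sum_{i\ge1}(a_i)_\#\cur{\partial Q^i}$. By (C3), this cycle is the boundary of a sum of $J$ oriented $n$-simplices, where
\[
J\le C\,\M(S)+C\sum_{i\geq0}\sigma_i^{n-1}.
\]
Parametrize their boundaries by maps $b_1,\dots,b_J$ on the boundary of a cube, with $\size(q\circ b_j)\le C$. In a finite subcomplex $Y$ of $\mathcal R^{(n-1)}$ we then have
\begin{equation}\label{eq:homology}
[a_0]=\sum_{i=1}^m[a_i]+\sum_{j=1}^J[b_j]\qquad\text{in }H_{n-1}(Y;\mathbb Z).
\end{equation}

\emph{Step 3: from homology to homotopy.} Let $Y'$ be the union of $Y$ with the cone over $Y^{(n-2)}$. The new simplices have dimension at most $n-1$, so $q$ extends to a Lipschitz map $Y'\to\G$. The $(n-2)$-skeleton of $Y'$ lies in the cone, so $Y'$ is $(n-2)$-connected. Since $n\ge3$, the Hurewicz theorem shows that \eqref{eq:homology} also holds in $\pi_{n-1}(Y')$.

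Thus there is a continuous map from $Q^0$, with $m+J$ disjoint holes removed, to $Y'$, that equals $a_0$ on $\partial Q^0$ and equals copies of $a_1,\dots,a_m,b_1,\dots,b_J$ on the boundaries of the holes. A finite polyhedron is a Lipschitz neighbourhood retract in a Euclidean space, so this map can be chosen Lipschitz. Its composition with $q$ is a perforated filling of $q\circ a_0$. By \eqref{eq:subadd},
\[
\D(q\circ a_0)\le\sum_{i=1}^m\D(q\circ a_i)+CJ.
\]
Together with \eqref{eq:close}, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:currents}
Let $n\ge3$ and suppose that $\G$ is $\LC_{n-2}$. Let $f:\partial Q\to\G$ be Lipschitz. If $f_\#\cur{\partial Q}=\partial T$ for a compactly supported integral current $T$ in $\G$, then $\D(f)=0$.
\end{proposition}

\begin{proof}
We may assume that $f$ is not constant. Fix $\eta>0$, and let $\varphi_j:E_j\to\G$, for $1\le j\le J$, be given by (C1). Extend them to maps $\Phi_j:\R^n\to\ell^\infty$ with a common Lipschitz constant $\lambda>0$, and put $V:=J+\sum_j|E_j|$.

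Fix $\tau\in(0,1/2)$. Call a dyadic cube $W$ of side $\rho$ \emph{$j$-good} if $|W\setminus E_j|\le\tau|W|$ and there is a $\lambda$-Lipschitz flat map $\mu_{j,W}$ with
\[
\|\Phi_j-\mu_{j,W}\|\le\varepsilon:=\tau\lambda\rho\qquad\text{on }W.
\]
By Lemma \ref{lem:Pansu}, almost every point of $E_j$ lies in a $j$-good cube for all small $\rho$. We choose $\rho\le1$ so small that $\varepsilon\le\size(f)$ and that, for every $j$, the union $U_j$ of the $j$-good cubes satisfies $|E_j\setminus U_j|\le\tau$. By the definition of good cubes, $|U_j|\le2|E_j|$ and $|U_j\setminus E_j|\le2\tau|E_j|$.

Let $H_{j,W}$ be the current given by the straight homotopy in $\ell^\infty$ between $\mu_{j,W}$ and $\Phi_j$ on $\partial W$. It is supported in $\G_\varepsilon$, and
\[
\partial H_{j,W}=(\Phi_j)_\#\cur{\partial W}-(\mu_{j,W})_\#\cur{\partial W},\qquad \M(H_{j,W})\le C\tau\lambda^n\rho^n.
\]
With the signs from (C1), put
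\[
S:=T-\sum_j\sum_{W\ j\text{-good}}\pm\big((\Phi_j)_\#\cur W-H_{j,W}\big).
\]
This is an integral current with compact support in $\G_\varepsilon$, and
\[
\partial S=f_\#\cur{\partial Q}-\sum_{j,W}\pm(\mu_{j,W})_\#\cur{\partial W},\qquad\M(S)\le\eta+C\tau\lambda^nV.
\]
The maps $\mu_{j,W}|_{\partial W}$ have no defect, and there are at most $2V\rho^{-n}$ of them. Lemma \ref{lem:Hurewicz} gives
\begin{align*}
\D(f)&\le C\eta+C\tau\lambda^nV+C\varepsilon\big(V\rho^{-n}(\lambda\rho)^{n-1}+\size(f)^{n-1}\big)\\
&\le C\eta+C\tau\big(\lambda^nV+\lambda\size(f)^{n-1}\big).
\end{align*}
We conclude by letting first $\tau\to0$ and then $\eta\to0$.
\end{proof}

\section{Construction of Lipschitz fillings in a nilpotent group}\label{sec:nilpotent}

In this section we pass between $N$ and its cone. The spaces $(\n,d_t)$ are rescaled copies of $N$, so they have the same connectedness and isoperimetric constants.

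\begin{lemma}\label{lem:approx}
Suppose that $N$ is $\LC_{n-2}$. Let $\Sigma$ be the union of the boundaries of the $k^n$ equal subcubes of $Q$, and let $U:\Sigma\to\G$ be $L$-Lipschitz, with $L>0$. For large $t$ there are $CL$-Lipschitz maps $U_t:\Sigma\to(\n,d_t)$ that converge uniformly to $U$. The constant $C$ does not depend on $k$.
\end{lemma}

\begin{proof}
By (N2), we can subdivide $\Sigma$ by grids of mesh $\rho_t\to0$ such that $|d_t-d_\infty|\le L\rho_t$ on $U(\Sigma)\times U(\Sigma)$. Put $U_t:=U$ on the vertices and apply Lemma \ref{lem:skeleton}. Then $U_t$ is $CL$-Lipschitz and $d_t(U_t,U)\le CL\rho_t$. By (N1) and (N2), $d_\infty(U_t,U)\to0$.
\end{proof}

A \emph{model} on a cube $P$ with centre $x_P$ is a map $x\mapsto g*\Lambda(x-x_P)$, with $g\in N$ and $\Lambda$ isotropic. Its \emph{slope} is $\|\Lambda\|$. The Lipschitz constant of a model in $N$ may grow with the side of $P$, so models do not directly provide fillings. The following lemma makes up for this.

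\begin{lemma}\label{lem:flat}
Suppose that $N$ is $\LC_{n-2}$. For every $a\ge1$ there are $\theta>0$ and $K$ with the following property. If $f:\partial P\to N$ is $a$-Lipschitz and lies within $\theta\ell(P)$ of a model of slope at most $a$, then $f$ has a $K$-Lipschitz reducing filling.
\end{lemma}

By rescaling, the lemma holds with the same constants for $(\n,*_t,d_t)$.

\begin{proof}
Put $\gamma:=1/s$. In this proof all constants may depend on $a$.

\emph{Step 1: models are almost homomorphisms.} Let $\Lambda$ be isotropic with $\|\Lambda\|\le2a$, and let $r\ge1$. We claim that
\begin{equation}\label{eq:quasi}
d\big(\Lambda x*\Lambda y,\Lambda(x+y)\big)\le C_1r^{1-\gamma}\qquad\text{for }|x|,|y|\le\sqrt n\,r.
\end{equation}
By the Baker--Campbell--Hausdorff formula, $w:=(\Lambda x*\Lambda y)^{-1}*\Lambda(x+y)$ is a fixed linear combination of iterated brackets of $\Lambda x$ and $\Lambda y$ of lengths $k\ge2$. Since $[\Lambda x,\Lambda y]\in\n^{(3)}$, a bracket of length $k$ lies in $\n^{(k+1)}$. Its norm is at most a constant times $r^k$. So the component of $w$ in $V_i$ is at most a constant times $r^{i-1}$, and (N1) gives \eqref{eq:quasi}. Since $d(0,\Lambda y)\le|\Lambda y|$, a model $\mu$ of slope at most $2a$, on a cube of side at most $r$, satisfies
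\begin{equation}\label{eq:coarse}
d(\mu(x),\mu(y))\le2a|x-y|+C_1r^{1-\gamma}.
\end{equation}

\emph{Step 2: one subdivision.} Let $\mu$ be a model on a cube $P$ of side $r\ge1$, and let $m\ge3$. The copy $\mu'$ of $\mu$ on $P_m$ is a model whose slope is $(1-2/m)^{-1}$ times that of $\mu$. Assume that this slope is at most $2a$.

Divide each side of $P_m$ into $2\lceil r^\gamma\rceil$ equal parts. The mesh of the resulting grid lies between $r^{1-\gamma}/12$ and $r^{1-\gamma}$. Restrict $\mu'$ to the vertices and apply Lemma \ref{lem:skeleton}. By \eqref{eq:coarse}, we get a map $u$ on the $(n-1)$-skeleton with
\[
\Lip(u)\le L,\qquad d(u,\mu')\le C_2r^{1-\gamma},
\]
where $L\ge a$ and $C_2$ do not depend on $r$ or $m$.

Call \emph{children} of $P$ the $2^n$ cubes obtained by halving $P_m$. Their sides lie in $[r/6,r/2]$, and $u$ is defined on their boundaries. By \eqref{eq:quasi}, on the boundary of each child $P'$ the map $u$ lies within $C_3\ell(P')^{1-\gamma}$ of a model on $P'$ with the same slope as $\mu'$. Here $C_3:=6(C_1+C_2)$.

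Let $B,K_1$ be given by Lemma \ref{lem:collar}(b) for $A=L$. Suppose that $f:\partial P\to N$ is $L$-Lipschitz and that
\begin{equation}\label{eq:condition}
d(f,\mu|_{\partial P})+C_2r^{1-\gamma}\le\frac r{Bm}.
\end{equation}
Then that lemma applies to $f$ and to the copy of $u|_{\partial P_m}$ on $\partial P$. It yields a $K_1L$-Lipschitz perforated filling of $f$ with two kinds of holes: the children, which carry $u$, and cubes of side at most $r/3$, which carry $1$-Lipschitz maps.

\emph{Step 3: iteration.} Put $\theta:=1/(16B)$ and $m(r):=\lfloor r^{\gamma/2}\rfloor$. Choose $r_*\ge1$ so large that, for all $r\ge r_*$,
\[
m(r)\ge3,\qquad C_2r^{1-\gamma}\le\theta r,\qquad(C_2+C_3)r^{1-\gamma}\le\frac r{Bm(r)},
\]
and that $\sum_i2/m(r_i)\le1/3$ whenever $r_i\ge r_*$ and $r_{i+1}\le r_i/2$ for all $i$.

Let $f$ be as in the statement. If $\ell(P)<r_*$, use (N3). Otherwise apply Step 2 with $m=8$. Then apply it to every descendant of side $r\ge r_*$, with $m=m(r)$. Condition \eqref{eq:condition} holds each time, by the choice of $r_*$. Along any line of descent the slope is multiplied by at most
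\[
\frac43\prod_i\Big(1-\frac2{m(r_i)}\Big)^{-1}\le\frac43\cdot\frac32=2,
\]
so it never exceeds $2a$. After finitely many steps all descendants have side less than $r_*$. They carry $L$-Lipschitz maps, and we fill them by (N3). The remaining holes have side at most $\ell(P)/3$ and carry $1$-Lipschitz maps. By the gluing rules, the Lipschitz constant does not depend on the number of steps.
\end{proof}

\begin{proposition}\label{prop:transfer}
If $\G$ is $\LC_{n-1}$ and $N$ is $\LC_{n-2}$, then $N$ is $\LC_{n-1}$.
\end{proposition}

\begin{proof}
Suppose that the hypothesis of Lemma \ref{lem:iteration} fails. Then there are $1$-Lipschitz maps on the boundaries of cubes of sides $t_j$ that have no $j$-Lipschitz reducing filling. By (N3), $t_j\to\infty$. After translating and rescaling, they become $1$-Lipschitz maps $f_j:\partial Q\to(\n,d_{t_j})$, with $Q=[0,1]^n$ and $f_j(0)=0$. By (N1), (N2) and the Arzel\`a--Ascoli argument, a subsequence converges uniformly to a $1$-Lipschitz map $f:\partial Q\to\G$. Let $U:Q\to\G$ be a $c$-Lipschitz extension of $f$, with $c\geq1$.

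Let $L\ge c$ be the Lipschitz bound that Lemma \ref{lem:approx} provides for the approximations of $U$. Let $\theta$ be given by Lemma \ref{lem:flat} for $a=12L$. Divide $Q$ into $k^n$ equal cells. Call a cell \emph{good} if on it $U$ lies within $\theta/(24k)$ of a $c$-Lipschitz flat map, and \emph{bad} otherwise. By Lemma \ref{lem:Pansu}, we can fix $k$ so that the bad cells have total volume at most $(12L)^{-n}$.

Let $U_j$ be the approximations of $U$ in $(\n,d_{t_j})$ on the boundaries of the cells. On a good cell $P$, write the flat map as $g*_\infty\Lambda(x-x_P)$. Since $*_t\to*_\infty$ and $d_t\to d_\infty$, for large $j$ the map $U_j|_{\partial P}$ lies within $\theta/(12k)$ of the model $g*_{t_j}\Lambda(x-x_P)$.

Regard $U_j$ as a perforated filling whose holes are all the cells. Use Lemma \ref{lem:move} to give the good holes side $1/(4k)$ and the bad holes side $3L/k$. This is allowed, since the total volume is at most $2\cdot4^{-n}\le2^{-n}$, and the map $h$ of that lemma does not depend on $j$.

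For large $j$, Lemma \ref{lem:collar}(b) applies to $f_j$ and $U_j|_{\partial Q}$, with $m=3$ and $A=L$. Insert a copy of $U_j\circ h$ in the hole $Q_3$. The bad holes now carry $1$-Lipschitz maps. The good holes have side $1/(12k)$ and carry $12L$-Lipschitz maps that lie within $\theta/(12k)$ of models of slope at most $12L$. Lemma \ref{lem:flat} provides reducing fillings for them. We have built reducing fillings of the $f_j$ with Lipschitz constants bounded independently of $j$, which is a contradiction.
\end{proof}

It remains to carry isoperimetric fillings from $N$ to the cone. We follow the method of \cite{Wenger}.

\begin{proposition}\label{prop:limit}
Let $n\ge3$. Suppose that $N$ is $\LC_{n-2}$ and has Euclidean filling functions up to dimension $n$. Then, for every Lipschitz map $f:\partial Q\to\G$, the cycle $f_\#\cur{\partial Q}$ bounds a compactly supported integral current in $\G$.
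\end{proposition}

\begin{proof}
Let $f_t:\partial Q\to(\n,d_t)$ be given by Lemma \ref{lem:approx} with $k=1$. Let $T_t$ be a filling of $(f_t)_\#\cur{\partial Q}$ of least mass in the Riemannian manifold $(\n,d_t)$. By the isoperimetric inequality, the masses $\M(T_t)$ are bounded.

Fix $x\in\spt T_t$, and let $\beta(r)$ be the mass of $T_t$ in the ball of radius $r$ around $x$. Minimality and slicing give $\beta(r)\le C\beta'(r)^{n/(n-1)}$ for almost every $r<\dist(x,\spt\partial T_t)$. Hence $\beta(r)\ge r^n/C$ in this range. So the support of $T_t$ stays at bounded distance from the image of $f_t$, and by (N1) all the supports lie in one compact set $\Omega\subset\n$.

The maps $\iota_t(x):=d_t(x,\cdot)|_\Omega$ embed $(\Omega,d_t)$ isometrically in the Banach space of continuous functions on $\Omega$. By (N2), they converge uniformly to $\iota_\infty$. For a sequence $t_j\to\infty$, the union of $\iota_\infty(\Omega)$ and of the sets $\iota_{t_j}(\Omega)$ is therefore compact. By (C2), a subsequence of $(\iota_{t_j})_\#T_{t_j}$ converges to an integral current supported in $\iota_\infty(\Omega)$. The maps $\iota_{t_j}\circ f_{t_j}$ are uniformly Lipschitz and converge uniformly to $\iota_\infty\circ f$. So the boundary of the limit is $(\iota_\infty\circ f)_\#\cur{\partial Q}$.
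\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:LEP}, conditions (i) and (ii) say that $\G$ and $N$, respectively, are $\LC_{n-1}$. That lemma also gives the last assertion of the theorem.

We argue by induction on $n$. For $n\geq3$, each of the four conditions implies the same condition for $n-1$. We may therefore assume that both $\G$ and $N$ are $\LC_{n-2}$. For $n=2$ this holds because they are geodesic.

(i)$\Rightarrow$(ii) is Proposition \ref{prop:transfer}.

(ii)$\Rightarrow$(iii). The quadratic bound for discs follows directly from $\LC_1$. By \cite[Corollary 1.2]{BWY}, a complete $\LC_{n-1}$ space of finite Nagata dimension satisfies the Euclidean isoperimetric inequalities for integral cycles of dimension at most $n-1$. This applies to $N$, which is doubling.

(iii)$\Rightarrow$(iv). By \cite[Corollary 1.9]{LWY}, if a locally compact geodesic space has a quadratic isoperimetric inequality, then its asymptotic cones have one for $W^{1,2}$ discs. This gives the assertion on curves. Spheres of dimension at most $n-2$ bound Lipschitz balls, and those of dimension $n-1\ge2$ are covered by Proposition \ref{prop:limit}.

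(iv)$\Rightarrow$(i). Every Lipschitz map $\partial Q\to\G$ has zero defect, by Proposition \ref{prop:Sobolev} if $n=2$ and by Proposition \ref{prop:currents} if $n\ge3$. Proposition \ref{prop:criterion} concludes the proof.
\end{proof}

Corollary \ref{cor:cone} follows, because (i) is invariant under biLipschitz maps of $\G$.

\begin{remark}
The theorem gives an algebraic obstruction to Euclidean filling functions in every dimension, which extends the one found by Wenger \cite{Wenger} for Dehn functions. Let $\mathfrak g$ be the Lie algebra of $\G$. Suppose that $\G$ has a lattice $\Gamma$ and that (iii) holds. We claim that, for $1\le k\le n$, the homology $H_k(\mathfrak g)$ is spanned by the classes $X_1\wedge\dots\wedge X_k$, where the $X_i\in V_1$ commute in $\mathfrak g$.

Indeed, let $\omega$ be a closed left-invariant $k$-form that vanishes on all such $k$-vectors. Lift a triangulation of $\Gamma\backslash\G$ to $\G$. By (i), there is an equivariant map from the $k$-skeleton to $(\G,d_\infty)$ that is Lipschitz on each simplex. It is equivariantly homotopic to the inclusion, because $\G$ is contractible. By Pansu's theorem, it pulls $\omega$ back to zero. So $\omega$ has no periods on $\Gamma\backslash\G$, and Nomizu's theorem \cite{Nomizu} gives $[\omega]=0$ in $H^k(\mathfrak g)$. The claim follows by duality.

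We do not know whether this algebraic condition is sufficient. We also do not know whether, in (iii), the bound on the Dehn function can be replaced by the corresponding bound for homological fillings of curves.
\end{remark}

\end{document}
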